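# Busemann G-spaces are finite-dimensional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Busemann G-space has finite covering dimension. This answers a question of Busemann from 1955. The proof computes local homology by stratum-preserving homotopies, lifts the resulting Thom class to stable cohomotopy, and bounds the dimension by a transfer. Combined with a fixed point theorem of Cauty, it also shows that compact connected projective planes and generalized polygons are finite-dimensional.

## 1. Introduction

A *G-space* is a metric space $(X,d)$ satisfying the following axioms.

* **(G1)** Closed bounded sets are compact.
* **(G2)** For $x\ne y$ there is $z\notin\{x,y\}$ with $d(x,z)+d(z,y)=d(x,y)$.
* **(G3)** For each $o\in X$ there is $\rho>0$ such that, for distinct $x,y\in B(o,\rho)$, some $z\ne y$ satisfies $d(x,y)+d(y,z)=d(x,z)$.
* **(G4)** For $x\neq y$, a point $z$ with $d(x,y)+d(y,z)=d(x,z)$ is determined by $d(y,z)$.

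Busemann [5] posed two basic problems. Is every G-space finite-dimensional? Is every finite-dimensional G-space a manifold? We settle the first and make no claim about the second.

### Previous results

Finite-dimensionality was known only under additional hypotheses.

* Berestovskii [1] proved it when small balls are convex.
* Berestovskii, Halverson and Repovš [2] weakened convexity to a uniform starlikeness condition on balls.
* In 2026, Fujioka and Gu proved that a G-space is a manifold if its squared distance functions are locally semiconvex [11], or if its small balls are convex [12].

The paper [12] also shows that the starlikeness condition of [2] can fail, and it records the general problem as open.

### New results

**Theorem A.** *Every G-space has finite covering dimension.*

Finite-dimensional G-spaces are ANR homology manifolds and satisfy invariance of domain [21, 2]. These properties therefore hold for all G-spaces.

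There is a parallel problem in incidence geometry. Löwen [18] proved that a compact connected projective plane of finite dimension has dimension $2$, $4$, $8$ or $16$. Knarr [15] and Kramer [16] proved that a compact connected generalized $m$-gon of finite dimension has $m\in\{3,4,6\}$. Finite dimension has remained a hypothesis in these theorems; see [19]. We remove it.

**Theorem B.** *Every compact connected generalized $m$-gon, $m\ge3$, has finite covering dimension. Hence $m\in\{3,4,6\}$, and every compact connected projective plane has dimension $2$, $4$, $8$ or $16$.*

Theorem B uses Cauty's Lefschetz theorem [6], which is stated in §6. Theorem A does not use it. Both theorems follow from one local statement.

**Definition.** A *model* is a locally compact separable metrizable space $U$ with a base point $o$ and the following two structures.

* **(C) Contraction.** There is a continuous map $c:U\times[0,1]\to U$ with $c_1=\mathrm{id}$, $c_0\equiv o$ and $c_t(o)=o$, such that $(x,t)\mapsto(c_t(x),t)$ is an open embedding of $U\times(0,1]$ into itself.
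* **(S) Subtraction.** There are an open neighbourhood $N$ of $o$ and a continuous map $\delta:N\times N\to U$ with $\delta(x,x)=o$ and $\delta(o,y)=y$, such that $(x,y)\mapsto(x,\delta(x,y))$ is an open embedding $N\times N\to N\times U$.

**Theorem C.** *If $U$ is a model and $H_*(U,U\setminus o;\mathbb Z)\neq0$, then $U$ has finite covering dimension.*

### Method and credit

The starting point is Friedman's proof of Poincaré duality on homotopically stratified spaces [10]. His idea is to replace missing charts by stratum-preserving homotopies and to do the local computations with singular chains. Finiteness of the local groups comes from pushing cycles into a compact set and applying Wilder's property $(P,Q)$ [10, §6]. Duality then follows from the local computation.

We apply this idea to powers of $U$, stratified by the diagonal. Friedman's theorems assume finite-dimensional strata, so we cannot quote them. Instead we reverse the logic and use duality to bound the dimension. Section 2 shows that the local homology is that of some $\mathbb R^n$. For finite-dimensional spaces, results of this type are due to Bredon [3], Löwen [18] and Bryant [4].

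Homological duality alone is not enough, because Dranishnikov's examples [9] yield infinite-dimensional homology manifolds. We need a Thom class given by a map to a sphere. Section 3 constructs one from cyclic power operations and the Segal–tom Dieck splitting. Section 4 uses it in a Pontryagin–Thom transfer and finishes with a suspension argument of a kind familiar from extension theory.

Homology is singular, with integer coefficients unless stated otherwise. We write $V^+$ for the one-point compactification of $V$, and $S^R=R^+$ for a real vector space $R$.

## 2. Local homology of a model

Products of models are models, and $\mathbb R$ is a model. Let $U$ be a model. We record four consequences of the definition.

**(M1)** Let $V$ be a neighbourhood of $o$. For each compact $C\subset U$ we have $c_t(C)\subset V$ for small $t$. Also, $c(B\times[0,1])\subset V$ for some neighbourhood $B$ of $o$. For $t>0$ we have $c_t^{-1}(o)=\{o\}$.

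**(M2)** We have $\delta(x,y)=o$ exactly when $x=y$. The inverse of the embedding in (S) has the form $(x,v)\mapsto(x,\mu(x,v))$ and is defined on an open neighbourhood of $N\times\{o\}$. Each $\mu(x,\cdot)$ is injective, $\mu(x,o)=x$, and $\mu(o,v)=v$.

**(M3)** For $(x,y)$ in an open neighbourhood of the diagonal of $N\times N$, the path
$$\lambda(x,y,t)=\mu\bigl(x,c_t\delta(x,y)\bigr),\qquad 0\le t\le1,$$
is defined. It runs from $x$ to $y$, and it is constant if $x=y$.

**(M4)** Every $x\in U$ has a neighbourhood homeomorphic to a neighbourhood of $o$, with $x$ corresponding to $o$. Indeed, use $y\mapsto\delta(c_tx,c_ty)$ for small $t>0$. By (M1), $U$ is therefore locally contractible.

**Lemma 2.1 (Wilder's property).** *If $C\subset O\subset U$, with $C$ compact and $O$ open, then $H_j(C)\to H_j(O)$ has finitely generated image.*

*Proof.* We use induction on $j$, the case $j<0$ being trivial. Call a compact subset of $O$ *good* if it has an open neighbourhood $P\subset O$ such that $H_j(P)\to H_j(O)$ has finitely generated image. By local contractibility, each point of $O$ has a good compact neighbourhood. So it suffices to show that the union of two good sets $C_1,C_2$ is good.

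Let $P_1,P_2$ be the corresponding neighbourhoods. Choose open sets $Q_i\supset C_i$ with compact closure in $P_i$. Let $E$ be the image of $H_j(Q_1\cup Q_2)$ in $H_j(P_1\cup P_2)$, and let $\partial$ be the Mayer–Vietoris boundary map.

The group $\partial E$ lies in the image of $H_{j-1}(\overline Q_1\cap\overline Q_2)\to H_{j-1}(P_1\cap P_2)$, so it is finitely generated by induction. The kernel of $\partial$ comes from $H_j(P_1)\oplus H_j(P_2)$, so its image in $H_j(O)$ is finitely generated. Hence the image of $E$ in $H_j(O)$ is finitely generated. ∎

**Lemma 2.2.** *Each group $H_j(U,U\setminus o)$ is finitely generated.*

*Proof.* This is clear for $j=0$, so let $j\ge1$. Choose compact sets $C,C'$ with $o\in\operatorname{int}C$ and $C\subset\operatorname{int}C'$.

The boundary of a relative cycle for $(U,U\setminus o)$ misses $c_t(C)$ for small $t>0$. By excision, $c_t$ induces an isomorphism
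$$H_j(U,U\setminus C)\to H_j(U,U\setminus c_t(C)).$$
It induces the identity on $H_j(U,U\setminus o)$, by the homotopy $c_s$, $t\le s\le1$. Consequently the map
$$H_j(C',C'\setminus C)\cong H_j(U,U\setminus C)\longrightarrow H_j(U,U\setminus o)$$
is onto.

Since $U$ is contractible, the boundary map embeds $H_j(U,U\setminus o)$ in $H_{j-1}(U\setminus o)$. By the surjectivity just proved, its image comes from the compact set $C'\setminus\operatorname{int}C$. Now apply Lemma 2.1. ∎

The next proof is a version of Atiyah's rotation trick.

**Proposition 2.3.** *Either $H_*(U,U\setminus o)=0$, or it is $\mathbb Z$ in one degree and zero in all others.*

*Proof.* For $x,y$ in a small open neighbourhood $B$ of $o$, concatenate the three homotopies
$$\bigl(x,\delta(c_tx,y)\bigr),\qquad \bigl(\lambda(x,y,t),\delta(x,y)\bigr),\qquad \bigl(y,\delta(x,c_{1-t}y)\bigr).$$
They lead from $(x,y)$ to $(y,\iota x)$, where $\iota x=\delta(x,o)$. By (M2) and (M3), each takes the value $(o,o)$ only when $x=y=o$.

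Let $\mathbb F$ be a field. Excision and the Künneth theorem give
$$a\otimes b=\pm\, b\otimes\iota_*a$$
for all homogeneous $a,b\in H_*(U,U\setminus o;\mathbb F)$. So any two nonzero homogeneous classes are proportional, and the total dimension over $\mathbb F$ is at most one.

The integral groups are finitely generated by Lemma 2.2. A nontrivial finite cyclic summand would contribute two dimensions over some $\mathbb F_p$. Hence the groups are free, of total rank at most one. ∎

## 3. A Thom map of degree one

In §§3 and 4 we prove Theorem C. Assume that $H_*(U,U\setminus o)\ne0$.

The space $(U\times\mathbb R^3)\setminus(o,0)$ is simply connected. To see this, apply van Kampen's theorem to the open sets $U\times(\mathbb R^3\setminus0)$ and $(U\setminus o)\times\mathbb R^3$. The first is simply connected. The inclusion of their intersection into the second is bijective on path components and on fundamental groups.

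It suffices to prove Theorem C for $U\times\mathbb R^3$, and we replace $U$ by this model. Every power $U^r$ is then the product of a model with $\mathbb R^3$. Proposition 2.3 and the theorems of Künneth and Hurewicz give an $n\ge3$ such that, for all $r\ge1$,
$$H_{rn}(U^r,U^r\setminus o)\cong\mathbb Z,\qquad U^r\setminus o\ \text{ is }(rn-2)\text{-connected}.\tag{1}$$
Here $o$ also denotes $(o,\dots,o)$.

Choose $f_0:S^{n-1}\to U\setminus o$ representing a generator of $H_{n-1}(U\setminus o)$, and put $f(tv)=c_tf_0(v)$. After composing with $c_\varepsilon$ for small $\varepsilon>0$, we have a map
$$f:D^n\to N,\qquad f^{-1}(o)=\{0\},$$
which represents a generator of $H_n(U,U\setminus o)$. Fix a compact neighbourhood $K$ of $o$ with
$$c(K\times[0,1])\subset N\setminus f(S^{n-1}).\tag{2}$$

From now on, $V$ and $V'$ denote open neighbourhoods of $o$ contained in $K$. Composing $f$ with the collapse $U\to U/(U\setminus V)=V^+$ gives a based map
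$$f_V:S^n=D^n/S^{n-1}\to V^+.$$
The *degree* of a based map $\theta:V^+\wedge S^k\to S^{n+k}$ will mean the degree of $\theta\circ(f_V\wedge1)$. The degrees of all such maps, for all $k$, form a subgroup $I(V)\subset\mathbb Z$.

**Proposition 3.1.** *There is an integer $k$ such that, for every $V$, there is a based map $V^+\wedge S^k\to S^{n+k}$ of degree one.*

We first prove four lemmas.

**Lemma 3.2.** *Given $\theta:V^+\wedge S^k\to S^{n+k}$ and any $V'$, there is a map $V'^+\wedge S^k\to S^{n+k}$ of the same degree, with the same $k$. In particular, $I=I(V)$ does not depend on $V$.*

*Proof.* For $0<t\le1$, define $e_t:U\to V^+$ to be $c_t^{-1}$ on $c_t(V)$ and the base point elsewhere. By (C), this is jointly continuous. By (2), every $e_t$ sends $f(S^{n-1})$ to the base point. Thus $e_tf\simeq e_1f=f_V$ as based maps on $S^n$.

For small $t$ we have $c_t(V)\subset V'$, so $e_t$ factors through a map $e:V'^+\to V^+$. Then $e\circ f_{V'}\simeq f_V$, and $\theta\circ(e\wedge1)$ is the required map. ∎

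**Lemma 3.3.** $I\ne0$.

*Proof.* Choose a class in $H^n(U,U\setminus o)$ which takes the value $1$ on $f$. The spaces $U$ and $U\setminus o$ are metrizable and locally contractible, so their singular and Čech cohomology agree [20, §6.9]. Restriction to the closed pair $(U,U\setminus V)$ and strong excision [20, §6.6] give a class $u\in\check H^n(V^+)$ such that $f_V^*u$ is a generator.

By continuity of Čech cohomology, $u$ is pulled back from a finite based complex $P$. By Serre's theorem, the map from stable cohomotopy $\{P,S^n\}$ to $H^n(P)$ is a rational isomorphism. So some stable map $V^+\to P\to S^n$ has nonzero degree. ∎

**Lemma 3.4.** *Let $p\ge2$, and let $\Delta=\{(x,\dots,x)\}\subset U^p$. Then $U^p\setminus\Delta$ is $(n(p-1)-2)$-connected.*

*Proof.* Let $g=(x,y_2,\dots,y_p):S^j\to U^p\setminus\Delta$, where $j\le n(p-1)-2$. The maps $c_t$ are injective for $t>0$. Applying them in every coordinate, we may assume that the image of $g$ is as close to $o$ as we wish.

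Put $v_i=\delta(x,y_i)$. At no point of $S^j$ are all the $v_i$ equal to $o$. Hence the homotopy
$$\bigl(c_tx,\ \mu(c_tx,v_2),\ \dots,\ \mu(c_tx,v_p)\bigr)$$
avoids $\Delta$. It joins $g$ to $(o,v_2,\dots,v_p)$. By (1), this last map is null-homotopic in $\{o\}\times(U^{p-1}\setminus o)\subset U^p\setminus\Delta$. ∎

Let $\Gamma$ be cyclic of prime order $p$, and let $P$ be a finite based complex with trivial action. The Segal–tom Dieck splitting ([7]; [17, Chapter V]) is an isomorphism
$$\operatorname*{colim}_R\,[P\wedge S^R,S^n\wedge S^R]_\Gamma\ \cong\ \{P,S^n\}\oplus\{P,S^n\wedge B\Gamma_+\},\tag{3}$$
natural in $P$. Here $R$ runs over the finite-dimensional orthogonal representations of $\Gamma$. For $P=S^n$, it is the decomposition of the Burnside ring as $\mathbb Z\cdot1\oplus\mathbb Z\cdot[\Gamma]$. The element $a+b[\Gamma]$ has degree $a$ on the fixed sphere and degree $a+pb$ on the whole sphere.

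**Lemma 3.5.** *Let $\Phi:V^+\wedge S^R\to S^n\wedge S^R$ be a based $\Gamma$-map, where $\Gamma$ acts trivially on $V^+$ and $S^n$. Suppose that $\Phi\circ(f_V\wedge1)$ has degree $a$ on the fixed sphere and degree $a'$ on the whole sphere. Then $(a'-a)/p\in I$.*

*Proof.* We first factor $\Phi$ through a finite complex. Regard its target as the unit sphere of a representation. Choose a finite partition of unity $(\chi_i)$ on $V^+$ and points $z_i\in V^+$ such that
$$\sup_w|\Phi(z,w)-\Phi(z_i,w)|<1\quad\text{whenever }\chi_i(z)>0.$$
Arrange that $z_0$ is the base point and that $\chi_0(z_0)=1$. Let $P$ be the nerve of the sets $\{\chi_i>0\}$, and let $\chi:V^+\to P$ be the canonical map.

For barycentric coordinates $(s_i)$ in $P$, normalize the nonzero vector $\sum s_i\Phi(z_i,w)$. This defines a based $\Gamma$-map $\Phi':P\wedge S^R\to S^n\wedge S^R$. The normalized linear homotopy gives $\Phi'\circ(\chi\wedge1)\simeq_\Gamma\Phi$.

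Take the second component of $\Phi'$ in (3), and compose it with the map induced by $B\Gamma_+\to S^0$. This gives a stable map $\beta:P\to S^n$. By naturality with respect to $\chi f_V:S^n\to P$, the degree of $\beta\chi$ is $(a'-a)/p$. ∎

*Proof of Proposition 3.1.* By Lemma 3.3, $I=d\mathbb Z$ with $d\ge1$. By Lemma 3.2, it suffices to show that $d=1$. Suppose that a prime $p$ divides $d$. Let $\Gamma=\mathbb Z/p$ act on $p$-fold products by cyclic permutation.

*Step 1: an equivariant disc normal to the diagonal.* Write $(\mathbb R^n)^p=\mathbb R^n\oplus W$, where $\mathbb R^n$ is the diagonal. The unit sphere $S(W)$ is a free $\Gamma$-complex of dimension $n(p-1)-1$. By Lemma 3.4, we can construct a $\Gamma$-map $S(W)\to U^p\setminus\Delta$, one orbit of cells at a time. Coning it off with $c$ gives a $\Gamma$-map
$$\gamma=(\gamma_1,\dots,\gamma_p):D(W)\to U^p,\qquad\gamma(0)=o,\qquad\gamma^{-1}(\Delta)=\{0\}.$$

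Put $K'=K\cup f(D^n)$, a compact subset of $N$. After composing $\gamma$ with $c_\varepsilon$ in each coordinate, for small $\varepsilon>0$, we can define
$$\Psi:K'\times D(W)\to U^p,\qquad\Psi(x,w)=\bigl(\mu(x,\gamma_1w),\dots,\mu(x,\gamma_pw)\bigr).$$
This map is equivariant, and $\Psi(x,0)=(x,\dots,x)$. Since $\mu(x,\cdot)$ is injective, $\Psi(x,w)$ lies in $\Delta$ only if $w=0$. Thus $\Psi^{-1}(o)=\{(o,0)\}$.

*Step 2: choice of $V$.* Let $V'=\operatorname{int}K$. By compactness, for all sufficiently small $V\subset V'$ we have $\Psi^{-1}(V^p)\subset V'\times\operatorname{int}D(W)$. Then $\Psi$ induces a based $\Gamma$-map
$$\overline\Psi:V'^+\wedge S^W\to(V^p)^+=(V^+)^{\wedge p}.$$
On fixed sets, this is the collapse $V'^+\to V^+$.

The singular disc $\Psi\circ(f\times1)$ meets $o$ only at its centre. It therefore defines a class in $H_{np}(U^p,U^p\setminus o)$. This group is generated by $f^{\times p}$, so
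$$[\Psi\circ(f\times1)]=m\,[f^{\times p}]$$
for some integer $m$. Singular chains have compact support, so the same relation holds in $H_{np}(U^p,U^p\setminus V^p)$ for sufficiently small $V$. Fix such a $V$. Collapsing the complement of $V^p$ gives
$$[\overline\Psi\circ(f_{V'}\wedge1)]=m\,[f_V^{\wedge p}]\quad\text{in }H_{np}\bigl((V^+)^{\wedge p}\bigr).\tag{4}$$

*Step 3: the power operation.* Since $I(V)=d\mathbb Z$, there is a map $\theta:V^+\wedge S^k\to S^{n+k}$ of degree $d$. Put $R=W\oplus(\mathbb R^k)^p$, and let $\Phi$ be the $\Gamma$-map
$$V'^+\wedge S^R\xrightarrow{\ \overline\Psi\wedge1\ }(V^+\wedge S^k)^{\wedge p}\xrightarrow{\ \theta^{\wedge p}\ }(S^{n+k})^{\wedge p}=S^n\wedge S^R.$$

On the fixed sphere, $\Phi\circ(f_{V'}\wedge1)$ is $\theta\circ(f_V\wedge1)$, which has degree $d$. By (4), its degree on the whole sphere is $m'd^p$, where $m'=\pm m$. Lemma 3.5, applied to $V'$, gives
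$$\frac{m'd^p-d}{p}\in d\mathbb Z.$$
So $p$ divides $m'd^{p-1}-1$. This is impossible, because $p$ divides $d$. ∎

## 4. The transfer and the dimension bound

Fix $k$ as in Proposition 3.1, and put $M=n+k$. We use two classical theorems [14, Chapter VI].

* **Borsuk's theorem.** Suppose that a map from a closed subset of a compact metrizable space to a sphere is homotopic to a map that extends over the whole space. Then it extends itself.
* **The extension criterion.** A compact metrizable space has dimension at most $r$ if and only if every map from a closed subset to $S^r$ extends over the whole space.

**Lemma 4.1.** *Let $A\subset K$ be closed, and let $\varphi:A\to S^n$ be continuous. There is a map $F:K\times S^M\to S^M\wedge S^n$ such that*
$$F(x,*)=*\quad(x\in K),\qquad F(x,s)=s\wedge\varphi(x)\quad(x\in A).$$

*Proof.* Extend $\varphi$ over a closed neighbourhood $A'$ of $A$ in $U$. Since $\dim D^n=n$, the map $\varphi f:f^{-1}(A')\to S^n$ extends to a map $\psi:D^n\to S^n$.

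By (M2), (M3), (2) and compactness, we can choose $V$ so small that the following hold.

1. If $x\in c(K\times[0,1])$ and $u\in S^{n-1}$, then $\delta(x,f(u))\notin V$.
2. If $x\in A$, $u\in D^n$ and $\delta(x,f(u))\in\overline V$, then the path $\lambda(x,f(u),\cdot)$ is defined and lies in $A'$.

Take $\theta:V^+\wedge S^k\to S^M$ of degree one. Regard it as a map on $U\times S^k$ that equals the base point outside $V\times\mathbb R^k$. Write points of $S^M=(D^n/S^{n-1})\wedge S^k$ as $u\wedge v$. By condition 1, the formula
$$\Theta_x(u\wedge v)=\theta\bigl(\delta(x,f(u)),v\bigr)$$
defines based self-maps of $S^M$ that depend continuously on $x\in c(K\times[0,1])$. The map $\Theta_o=\theta\circ(f_V\wedge1)$ has degree one.

Define a map on all of $K\times S^M$ by
$$F_0(x,u\wedge v)=\Theta_x(u\wedge v)\wedge\psi(u).$$
We deform its restriction to $A\times S^M$ in three stages.

First use the homotopy
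$$\Theta_x(u\wedge v)\wedge\varphi\bigl(\lambda(x,f(u),1-t)\bigr)$$
where $\delta(x,f(u))\in\overline V$, and the base point where $\delta(x,f(u))\notin V$. The first formula is defined by condition 2. The two formulas are given on closed sets and agree on the overlap, so the homotopy is continuous. It leads from $F_0$ to $(x,s)\mapsto\Theta_x(s)\wedge\varphi(x)$.

Next use $\Theta_{c_{1-t}x}(s)\wedge\varphi(x)$, which ends at $\Theta_o(s)\wedge\varphi(x)$. Finally, use a based homotopy from $\Theta_o$ to the identity.

All three stages send $A\times\{*\}$ to the base point. Borsuk's theorem, applied to the closed set $(A\times S^M)\cup(K\times\{*\})$, now gives $F$. ∎

The neighbourhood $V$ in this proof depends on $\varphi$, but the number $M$ does not. This uniformity gives the dimension bound.

*Proof of Theorem C.* We show that $\dim K\le M+n$. Let $B\subset K$ be closed, and let
$$g:B\to S^M\wedge S^n=(\mathbb R^M\times\mathbb R^n)^+$$
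be continuous.

Use maximum norms. Define $\kappa_j:S^j\to S^j$ by $\kappa_j(v)=v/(1-2|v|)$ for $|v|<1/2$, and $\kappa_j(v)=*$ otherwise. The map $\kappa=\kappa_M\wedge\kappa_n$ is homotopic to the identity. By Borsuk's theorem, it suffices to extend $\kappa g$ over $K$.

Let $B_0=g^{-1}([-1,1]^{M+n})$, and write $g=(a,b)$ on $B_0$. By Tietze's theorem, extend $a$ to a map $K\to\mathbb R^M$. Put
$$A=\{x\in B:|a(x)|\le1/2\}.$$
Define $\varphi:A\to S^n$ to be $\kappa_nb$ on $A\cap B_0$ and the base point on $A\setminus B_0$. A point of $A$ in the frontier of $B_0$ in $B$ has $|b|=1$, so $\varphi$ is continuous.

Let $F$ be given by Lemma 4.1, and define
$$\widetilde g(x)=F\bigl(x,\kappa_Ma(x)\bigr),\qquad x\in K.$$
On $A\cap B_0$ this equals $\kappa_Ma\wedge\kappa_nb=\kappa g$. On the rest of $B$, both $\widetilde g$ and $\kappa g$ equal the base point. So $\widetilde g$ extends $\kappa g$, and $\dim K\le M+n$.

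Every compact subset of $U$ embeds in $K$ by some $c_t$. The countable sum theorem now gives $\dim U\le M+n$. ∎

## 5. Proof of Theorem A

Let $X$ be a G-space with more than one point. By (G1), (G2) and Menger's theorem, any two points are joined by a segment. Fix $o\in X$, and take $\rho$ as in (G3). We recall two standard facts from [5], with their proofs.

**(a)** *Distinct points $x,y\in B(o,\rho)$ are joined by only one segment.*

Choose $z$ as in (G3). A point $w$ between $x$ and $y$ satisfies $d(z,y)+d(y,w)=d(z,w)$. By (G4), it is determined by $d(y,w)$.

**(b)** *For distinct $x,y\in B(o,\rho/2)$ and $0\le s\le\rho/2$, there is exactly one $z$ with $d(y,z)=s$ and $d(x,z)=d(x,y)+s$.*

Uniqueness is (G4). The values of $s$ for which $z$ exists form a closed interval, by (G1) and the existence of segments. If this interval ended before $\rho/2$, then (G3), applied to $x$ and the last point $z$, would prolong it.

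The points given by (a) and (b) depend continuously on the data, because they are the unique solutions of closed conditions in a compact set.

**The ball $U=B(o,r)$, with $r=\rho/10$, is a model.** Let $c_t(x)$ be the point on the segment from $o$ to $x$ at distance $t\,d(o,x)$ from $o$. By (a) and (b), the map $(x,t)\mapsto(c_tx,t)$ is a homeomorphism of $U\times(0,1]$ onto its open subset $\{(y,t):d(o,y)<tr\}$. This proves (C).

For $a,y\in U$, let $\sigma_a(y)$ be the reflection of $y$ in $a$. This is the unique $z\in X$ with $d(a,z)=d(a,y)$ and $d(y,z)=2d(a,y)$. These conditions are symmetric in $y$ and $z$. So the continuous map
$$T(x,y)=\bigl(x,\sigma_{c_{1/2}(x)}(y)\bigr)$$
is an involution of the open neighbourhood $(U\times U)\cap T^{-1}(U\times U)$ of $(o,o)$. Likewise, $\sigma_o$ is an involution of $U$.

For $x,y$ in a small open neighbourhood $N$ of $o$, put
$$\delta(x,y)=\sigma_o\bigl(\sigma_{c_{1/2}(x)}(y)\bigr).$$
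Then $\delta(x,x)=o$ and $\delta(o,y)=y$. The map $(x,y)\mapsto(x,\delta(x,y))$ equals $(1\times\sigma_o)\circ T$, so it is an open embedding. This proves (S).

**The local homology is nonzero.** Let $S$ be the metric sphere of radius $r/2$ about $o$. It is compact and nonempty, and $U\setminus o\cong S\times(0,r)$. The reflection $\sigma_o$ is a free involution of $S$. Let $w\in H^1(S/\sigma_o;\mathbb F_2)$ be the class of the resulting double cover. Finitely many open sets on which $w$ vanishes cover $S/\sigma_o$, so $w$ is nilpotent.

Suppose that $H_*(U,U\setminus o)=0$. Then $S$ is acyclic. The Gysin sequence shows that multiplication by $w$ is injective on $H^*(S/\sigma_o;\mathbb F_2)$. This contradicts the nilpotence of $w$.

**Conclusion.** Theorem C gives $\dim U<\infty$. Call two points of $X$ equivalent if they have homeomorphic pointed open neighbourhoods. Since $o$ was arbitrary, (M4) shows that the equivalence classes are open. As $X$ is connected, there is only one class.

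So every point of $X$ has a neighbourhood of dimension at most $\dim U$. Since $X$ is separable, the countable sum theorem gives $\dim X\le\dim U<\infty$. ∎

## 6. Proof of Theorem B

A *generalized $m$-gon* is a point-line geometry whose incidence graph has diameter $m$, girth $2m$ and all valencies at least three. Projective planes are the case $m=3$. The polygon is *compact connected* if its point and line spaces are compact connected Hausdorff spaces, and the shortest path between two elements at distance $m-1$ depends continuously on them. Its dimension is that of its point space.

A *panel* is the set of points on a line or the set of lines through a point. We use the following standard facts, which need no assumption on dimension ([13]; [16, §§1.7–1.8 and Chapter 2]).

* **(P1)** Every panel is compact, metrizable and topologically homogeneous. The point space is covered by open sets homeomorphic to finite products of once-punctured panels.
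* **(P2)** Let $L$ be a panel with distinct elements $o,\infty$. The space $U=L\setminus\{\infty\}$ has continuous operations $+$ and $-$ satisfying
$$(y+x)-x=(y-x)+x=y,\qquad x+o=o+x=x.$$
* **(P3)** There are a path-connected punctured panel $U'$, distinct elements $0,1\in U'$, and a continuous product $U\times U'\to U$ with $x\cdot1=x$ and $x\cdot0=o\cdot a=o$. The map $(x,a)\mapsto(x\cdot a,a)$ is a homeomorphism of $U\times(U'\setminus0)$.

A space is *locally equiconnected* if the pairs $(x,y)$ in some neighbourhood of its diagonal can be joined by paths that depend continuously on $(x,y)$ and are constant when $x=y$. We use two further published results.

* **Cauty [6].** A self-map of a compact metrizable locally equiconnected space has a fixed point if its Lefschetz number is nonzero. In particular, if such a space is acyclic, every self-map has a fixed point.
* **Dold [8].** A locally trivial bundle with contractible fibre over a paracompact base has a section.

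Let $L$ and $U$ be as in (P2). Choose an arc $a(t)$ from $0$ to $1$ in $U'$. The formulas
$$c_t(x)=x\cdot a(t),\qquad\delta(x,y)=y-x$$
make $U$ a model. In particular, $U$ is contractible. By homogeneity, so is $L\setminus o$.

**The panel $L$ is locally equiconnected.** By (M3) and homogeneity, $L$ has a finite open cover $N_1,\dots,N_r$ with path systems $\lambda_i$ defined near the diagonal of $N_i\times N_i$. Choose continuous functions $\chi_i:L\to[0,1]$, supported in $N_i$, with $\max_i\chi_i\equiv1$.

Given $(x,y)$ sufficiently close to the diagonal, move $y$ in $r$ successive stages. At stage $i$, move its current position $y'$ along $t\mapsto\lambda_i(x,y',1-t\chi_i(x))$, making no move if $\chi_i(x)=0$. At a stage with $\chi_i(x)=1$ the point reaches $x$, and it stays there afterwards. The resulting path depends continuously on $(x,y)$ and is constant when $x=y$.

**The panel $L$ has a self-map without fixed points.** The map $(x,y)\mapsto(x,y+x)$ is a homeomorphism of $U\times U$ over the first factor. It extends to a homeomorphism of $U\times L$ that fixes $U\times\{\infty\}$, because it and its inverse are proper over compact subsets of the first factor. It carries $U\times\{o\}$ onto the diagonal.

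Thus the first projection $(L\times L)\setminus\Delta\to L$ is trivial over $U$, with contractible fibre $L\setminus o$. By homogeneity it is locally trivial everywhere. Dold's theorem gives a section $x\mapsto(x,s(x))$, and $s$ has no fixed point.

**Conclusion.** By Cauty's theorem, $L$ is not acyclic. Therefore
$$H_*(U,U\setminus o)\cong H_*(L,L\setminus o)\cong\widetilde H_*(L)\ne0.$$
By Theorem C, every punctured panel is finite-dimensional. By (P1) and compactness, the point space is finite-dimensional. The remaining assertions follow from the theorems of Löwen, Knarr and Kramer quoted in §1. ∎
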